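# The Sakellaridis–Venkatesh Plancherel conjecture for $GL_n\backslash SO_{2n}$ and $GL_n\backslash SO_{2n+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local conjecture of Sakellaridis and Venkatesh, in its direct integral form, for $GL_n\backslash SO_{2n}$ and $GL_n\backslash SO_{2n+1}$ over every $p$-adic field and in every rank. In the even case we determine the spectrum completely. We also prove their support conjecture for the forms with $U_n$ in place of $GL_n$. The proof takes an idea of Bravi and Gandini, placing a spherical variety between two symmetric varieties, from finite-dimensional representations to $p$-adic harmonic analysis.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$. To a spherical variety $X$ under a split group $G$, Sakellaridis and Venkatesh attach a morphism $\check G_X\times SL_2\to\check G$. It turns each tempered parameter $\phi$ with values in $\check G_X$ into an Arthur parameter of $G$. They conjecture:

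* **(S)** The support of $L^2(X)$ lies in the union of the resulting Arthur packets [SV, Conjecture 1.3.1].
* **(P)** More precisely, $L^2(X)=\int^\oplus\mathcal H_\phi\,d\phi$. Here $d\phi$ is the natural measure class on tempered parameters, and $\mathcal H_\phi$ is a possibly zero direct sum of members of the packet attached to $\phi$ [SV, §1.3 and Conjecture 16.2.2].

**Previous results.** Gan and Gomez [GG] proved many cases of low rank. In unbounded rank, besides the group case and the strongly tempered cases, the known families include:

* the Galois symmetric spaces of $GL_n$ (Beuzart-Plessis [BP]);
* $Sp_{2n}\backslash GL_{2n}$ (Lapid–Offen [LO]);
* $(GL_n\times GL_n)\backslash GL_{2n}$ (Duhamel [Du]);
* $Sp_{2n}\backslash GL_{2n+1}$ (Mukherjee [Mu]).

We treat
$$X_{2n}=GL_n\backslash SO_{2n},\qquad X_{2n+1}=GL_n\backslash SO_{2n+1}.$$
To my knowledge, the conjecture was known for these spaces and their forms only in small rank, through exceptional isogenies and theta correspondence. See [GG] and, for $U_2\backslash SO_5$, Wan [Wa]. For irreducible supercuspidal parameters, the representations $J(\phi)$ below occur in the work of Jiang, Nien and Qin on generalized Shalika models [JNQ]. The odd family is not wavefront, so the scattering theory of [SV] does not apply to it.

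### Results

Throughout, $n\ge2$, $m=\lfloor n/2\rfloor$ and $m'=\lceil n/2\rceil$. We write $\nu=|\det|$, and $\rtimes$ denotes normalized parabolic induction. Let $\Phi_m$ be the set of classes of tempered symplectic representations of $W_F\times SL_2(\mathbb C)$ of dimension $2m$. The dual data [KS] are
$$Sp_{2m}\times SL_2\xrightarrow{\ \otimes\ }SO_{4m}\subset SO_{2n}\quad\text{for }X_{2n},\qquad Sp_{2m'}\times Sp_{2m}\subset Sp_{2n}\quad\text{for }X_{2n+1},$$
with trivial $SL_2$ in the second case.

The subgroup $GL_{2m}\subset SO_{4m}$ preserves two Lagrangians. Let $P$ be the stabilizer of a Lagrangian meeting each of them in dimension $m$. For $\phi\in\Phi_m$, let $\rho_\phi$ be the associated representation of $GL_{2m}(F)$. Let $J(\phi)$ be the unique irreducible subrepresentation of $\operatorname{Ind}_P^{SO_{4m}}(\rho_\phi\nu^{-1/2})$.

**Theorem A.** *Conjecture (P) holds for $X_{2n}$ and $X_{2n+1}$. More precisely:*

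1. $\displaystyle L^2(X_{4m})\cong\int_{\Phi_m}^\oplus J(\phi)\,d\phi$ *and* $\displaystyle L^2(X_{4m+2})\cong\int_{\Phi_m}^\oplus 1\rtimes J(\phi)\,d\phi$.
2. $\displaystyle L^2(X_{2n+1})\cong\int^\oplus_{\Phi_{m'}\times\Phi_m}\mathcal H_{\phi_1,\phi_2}\,d\phi_1\,d\phi_2$, *where $\mathcal H_{\phi_1,\phi_2}$ is a possibly zero direct sum of members of the tempered packet $\Pi_{\phi_1\oplus\phi_2}$.*

In particular, the relative discrete series of $X_{4m}$ consists exactly of the $J(\phi)$ with $\phi$ discrete.

The other two theorems hold more generally. Let $E$ be a quadratic étale $F$-algebra with character $\eta$. Let $\widehat W=W\perp Ee$ be a nondegenerate hermitian $E$-module, with $W$ of rank $n$. Regard hermitian modules as quadratic spaces over $F$ through $q(x)=\langle x,x\rangle$, and put
$$\widehat G=SO(\widehat W)\ \supset\ G=\operatorname{Stab}(e)\ \supset\ H=SO(W),\qquad \widehat K=U(\widehat W),\quad K=U(W).$$
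Assume that $G$, a form of $SO_{2n+1}$, is split. Then $H$ and $\widehat G$ are quasi-split, and every $W$ with $SO(W)$ quasi-split occurs for a suitable $e$. By Witt's theorem $\widehat K$ is transitive on the quadric through $e$, with stabilizer $K$. Hence
$$K\backslash H\ \hookrightarrow\ X:=K\backslash G\ =\ \widehat K\backslash\widehat G.\tag{1}$$
For $E=F\times F$ this reads $X_{2n}\hookrightarrow X_{2n+1}=X_{2n+2}$. Put $\epsilon_n=0$ for even $n$ and $\epsilon_n=1\oplus\eta$ for odd $n$. Let $S_2$ be the standard representation of Arthur's $SL_2$.

**Theorem B.** *The support of $L^2(K\backslash H)$ lies in $\bigcup_{\phi\in\Phi_m}\Pi_{\phi\boxtimes S_2\oplus\epsilon_n}$. The support of $L^2(K\backslash G)$ lies in $\bigcup_{(\phi_1,\phi_2)\in\Phi_{m'}\times\Phi_m}\Pi_{\phi_1\oplus\phi_2}$.*

For example, a $K$-distinguished supercuspidal representation of $G$ embeds in $C_c^\infty(X)$, so its parameter splits into symplectic summands of dimensions $2m'$ and $2m$.

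For $w\in W_F$, let $t_w$ be the element of the Bernstein centre that acts on an irreducible representation by the trace of $w$ on its infinitesimal parameter (§2). The centres of all three groups act on $C_c^\infty(X)$. That of $H$ acts through $C_c^\infty(X)=\operatorname{ind}_H^GC_c^\infty(K\backslash H)$.

**Theorem C.** *On $C_c^\infty(X)$,*
$$t_w^{\widehat G}+t_w^H=\big(|w|^{1/2}+|w|^{-1/2}\big)\,t_w^G+1+\eta(w).$$

I do not determine which $\mathcal H_{\phi_1,\phi_2}$ are nonzero, and (P) does not ask for this. When $E$ is a field, I prove (S) but not (P).

### Method

Bravi and Gandini [BG, §6.1] use (1) over $\mathbb C$ to split the root datum of $X_{2n+1}$ into those of two symmetric varieties. Their aim is to multiply spherical functions. Kassel and Kobayashi [KK] use the same geometry to relate invariant differential operators, and Theorem C is a $p$-adic analogue of their relations.

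We apply the Bravi–Gandini splitting at a real place of a number field. There it shows that two Galois representations have complementary Hodge–Tate weights, which forces a global parameter to split. A globalization argument in the style of [BLS] and [SV, §16] then gives Theorems B and C. We use (1) a second time to find the measure: the $\widehat G$-spectrum can be read off from a part of the $H$-spectrum on which everything reduces to the Whittaker–Plancherel theorem.

## 2. Quoted results

We use Arthur's classification [Ar]. Its remaining inputs are supplied by [AGIKMS] and, for the twisted weighted fundamental lemma, by the preprint [HD]. Packets of $SO_{2n}$ are taken to be stable under $O_{2n}$.

The *infinitesimal parameter* of a Langlands or Arthur parameter is the representation $\lambda$ of $W_F$ obtained by putting $\operatorname{diag}(|w|^{1/2},|w|^{-1/2})$ in each $SL_2$. For an irreducible $\sigma$, we write $\lambda_\sigma$ for that of its Langlands parameter. A tempered parameter $\phi$ is determined by $\lambda_\phi$.

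The first two facts concern quasi-split orthogonal groups over $F$.

**(F1)** If $\sigma$ is a constituent of $\rho\rtimes\sigma_0$, with $\rho$ and $\sigma_0$ irreducible, then $\lambda_\sigma=\lambda_\rho\oplus\lambda_{\sigma_0}\oplus\lambda_\rho^\vee$. If $\sigma\in\Pi_\psi$, then $\lambda_\sigma=\lambda_\psi$. See [Mœ, Mo, Xu]. The first assertion shows that $t_w$ exists.

**(F2)** If $\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee$, then $\Pi_\psi$ consists of the constituents of $\xi\rtimes\sigma_0$ for $\sigma_0\in\Pi_{\psi_0}$. Here $\xi$ is the unitary representation of a general linear group with Arthur parameter $\psi_1$ [Ar, Proposition 2.4.3].

The next two facts concern a totally real field $k$.

**(F3)** [Ta] Let $V$ be a totally definite quadratic space with $SO(V)$ quasi-split at all finite places. Each automorphic representation $\pi$ of $SO(V)$ has a parameter $\psi=\boxplus_i\Pi_i[d_i]$, with $\Pi_i$ self-dual and cuspidal. One has $\pi_v\in\Pi_{\psi_v}$ at finite places, and the infinitesimal characters match at real places. If $d_i\equiv\dim V\pmod 2$, then $\Pi_i$ is symplectic, and so are its local parameters.

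Call a sum of symplectic cuspidal representations *regular* if, at every real place, its infinitesimal character consists of distinct elements of $\frac12+\mathbb Z$.

**(F4)** ([BLGGT, Theorem 2.1.1], [Ca]) A regular $\Pi$ is tempered at all finite places. Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$. There is a semisimple $\ell$-adic Galois representation $r(\Pi)$ whose Frobenius eigenvalues at almost all $v$ are $q_v^{1/2}$ times the Satake eigenvalues. With a suitable sign convention, its Hodge–Tate weights at the embedding attached to a real place $u$ are the entries of the infinitesimal character of $\Pi_u$, plus $\frac12$.

The set $\Phi_m$ is a countable disjoint union of *components*. Each has the form
$$\{\phi_0\oplus\phi_{\rho_\chi}\oplus\phi_{\rho_\chi}^\vee\},\qquad \rho_\chi=\rho_1\chi_1\times\dots\times\rho_r\chi_r.\tag{2}$$
Here $\phi_0$ is a fixed discrete symplectic parameter, the $\rho_i$ are fixed discrete series, and $\chi$ runs over the compact torus of unitary unramified characters. Haar measure on these tori defines the class $d\phi$. For an irreducible tempered representation $\rho$ of $GL_d$, let $S(\rho)$ be the Speh representation of $GL_{2d}$ with Arthur parameter $\phi_\rho\boxtimes S_2$.

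**Lemma 1.** *Both unions in Theorem B are closed in the unitary dual.*

*Proof.* Bernstein components are open and closed in the unitary dual. By (F1), the restriction of $\lambda_\sigma$ to inertia is constant on each of them. So each meets the packets of only finitely many components of $\Phi_m$, or of $\Phi_{m'}\times\Phi_m$.

By (F2), one such component contributes the constituents of finitely many families $I_\chi$ of unitarily induced representations, with $\chi$ in a compact torus $\mathcal T$. Each family maps the group $C^*$-algebra into the algebra of continuous functions from $\mathcal T$ to compact operators. The irreducible representations of that algebra are evaluations. By [Di, 2.10.2], an irreducible representation weakly contained in the family is therefore a constituent of some $I_\chi$. ∎

We write $\operatorname{ind}$ for unnormalized compact induction and $\delta_S=|\det\operatorname{Ad}|$ for the modulus of $S$. For $M$ unimodular,
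$$\operatorname{Hom}_M(\operatorname{ind}_S^M\xi,\mu)=\operatorname{Hom}_S(\xi,\delta_S\mu).\tag{3}$$
We identify $\mathfrak{so}(V)$ with $\bigwedge^2V$ and fix a nontrivial additive character $\theta$ of $F$.

## 3. Two lemmas for unramified places

**Lemma 2.** *Suppose that $E$ is split or $W$ has Witt index $m$. If $\tau$ is a $K$-distinguished constituent of a principal series of $H$, then for some characters $\chi_i$ of $F^\times$,*
$$\lambda_\tau=\bigoplus_{i=1}^m(\chi_i\oplus\chi_i^{-1})\otimes(\nu^{1/2}\oplus\nu^{-1/2})\ \oplus\ \epsilon_n.$$

*Proof.* When $E$ is split, write $W=L\oplus L^*$ and $K=GL(L)$. In that case we prove the statement for $(K,\mu\circ\det_L)$-distinction, with $\epsilon_n$ replaced by $\mu\oplus\mu^{-1}$ for odd $n$. We use induction on the rank; ranks $0$ and $1$ are trivial.

Write $\tau$ as a quotient of $\chi\rtimes\tau'$ with $\tau'$ irreducible. The functional is nonzero on the subquotient of $\chi\rtimes\tau'$ belonging to some $K$-orbit of isotropic lines $Fx$.

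Suppose first that $Ex$ is free. These lines form one orbit. Put $W''=(Ex)^\perp/Ex$. The stabilizer of $Fx$ is $(F^\times\times U(W''))\ltimes N$, with $N$ a Heisenberg group. Its modulus on $F^\times$ is $\nu^{2n-2}$, and $\mu\circ\det$ is trivial on $F^\times$. In $SO(x^\perp/Fx)$, the group $N$ maps onto the unipotent radical of the stabilizer of the line $Ex/Fx$.

By (3), the corresponding normalized Jacquet module of $\tau'$ has a constituent $\chi'\otimes\tau''$, with $\tau''$ distinguished in the same sense and
$$\chi\nu^{n-1}\cdot\chi'\nu^{n-2}=\nu^{2n-2}.$$
So $\chi=\chi_1\nu^{1/2}$ and $\chi'=\chi_1^{-1}\nu^{1/2}$ for some $\chi_1$. Apply induction to $\tau''$.

Otherwise $E$ is split and, by symmetry, $x\in L$. The stabilizer is a parabolic subgroup of $GL(L)$ with modulus $|t|^{n-1}|\det g|^{-1}$. Now (3) gives $\chi=\mu$ and shows that $\tau'$ is $\mu\nu^{-1}$-distinguished. For odd $n$, induction gives the result at once. For even $n$, the four characters $\mu^{\pm1},(\mu\nu^{-1})^{\pm1}$ form one more block of the required shape. ∎

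**Lemma 3.** (a) *Let $V\subset V^+$ be quadratic spaces of dimensions $N$ and $N+1$, with $N\geq4$ even and $SO(V^+)$ split. Let $\sigma$ be a representation of $SO(V^+)$ of finite length that has a nonzero $SO(V)$-map to $(\chi\circ\det_2)\rtimes\tau'$. Then $\chi$ occurs in the infinitesimal parameter of a constituent of $\sigma$.*

(b) *Let $\pi$ and $\sigma$ be irreducible unramified representations of $\widehat G$ and $G$ with $\operatorname{Hom}_G(\pi,\sigma)\ne0$. If $\pi$ is a direct summand of $(\chi\circ\det_2)\rtimes\pi'$, then $\chi$ occurs in $\lambda_\sigma$.*

*Proof.* (a) Let $Y=\langle y_1,y_2\rangle$ be the isotropic plane. Let $U\subset U^+$ be the unipotent radicals of its stabilizers in $SO(V)$ and $SO(V^+)$, so that $U^+/U\cong Y$. Frobenius reciprocity gives a nonzero functional on $\sigma_U$ that transforms under $GL(Y)$ by $\chi\nu^{(N-3)/2}\circ\det$.

If it factors through $\sigma_{U^+}$, then the normalized Jacquet module has the $GL(Y)$-quotient $\chi\nu^{-1/2}\circ\det$. The cuspidal support of this quotient contains $\chi$.

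Otherwise it is nonzero on the kernel of $\sigma_U\to\sigma_{U^+}$. By [BZ, §3], this kernel is compactly induced from the representation $(\sigma_U)_{Y,\theta}$ of the group of matrices $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$. Here the character of $Y$ is trivial on $Fy_1$. By (3) we obtain a functional that transforms by $\chi(a)|a|^{(N-1)/2}$. It is invariant under $U$, under $Fy_1\subset Y$, and under the entry $b$. Hence it is invariant under the unipotent radical of the stabilizer of $Fy_1$ in $SO(V^+)$. That parabolic has modulus $|a|^{N-1}$, so $\chi$ is a normalized exponent of $\sigma$. In both cases (F1) concludes.

(b) We use a standard device from the Gross–Prasad setting. Put $V^+=\widehat W\perp\langle-q(e)\rangle$, which is the sum of $e^\perp$ and a hyperbolic plane. Let $\omega$ be a ramified character. The two $\widehat G$-orbits of isotropic lines in $V^+$ give an exact sequence
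$$0\to\operatorname{ind}_G^{\widehat G}\sigma^\vee\to(\omega\rtimes\sigma^\vee)|_{\widehat G}\to\omega\nu^{1/2}\rtimes\sigma'\to0,$$
where $\sigma'$ is a restriction of $\sigma^\vee$. The last term has no component in the Bernstein block of $\pi^\vee$. Hence
$$\operatorname{Hom}_{\widehat G}(\omega\rtimes\sigma^\vee,\pi^\vee)=\operatorname{Hom}_G(\pi,\sigma)\neq0.$$
By (a), the unramified character $\chi^{-1}$ occurs in $\omega\oplus\lambda_\sigma\oplus\omega^{-1}$. Since $\lambda_\sigma$ is self-dual, it contains $\chi$. ∎

## 4. Splitting a global parameter

In this section $E/k$ is a CM extension and $\widehat W=W\perp Ee$ is totally positive definite. We assume that $G$ is split at all finite places, so (F3) applies to all three groups. Fix a real place $u$. An automorphic representation of $H$ is *distinguished* if it has a nonzero $K(\mathbb A)$-invariant functional, and likewise for $\widehat G$.

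**Lemma 4.** *Let $\tau$ be a distinguished automorphic representation of $H$. Suppose that the infinitesimal character of $\tau_u$ does not contain three consecutive integers. Then $\tau$ has parameter $\Pi[2]\boxplus\epsilon_n$, with $\Pi$ regular of degree $2m$.*

*Proof.* The hypothesis forces all $d_i\le2$, so the parameter is $\Pi[2]\boxplus\Pi'[1]$. At each real place, the entries of the infinitesimal character of $\tau$ are integers, distinct except for a possible double zero. Hence $\Pi$ is regular, and it is tempered by (F4).

At unramified places, the characters in $\Pi'_v$ have real exponents in $(-\frac12,\frac12)$ [JS]. So all exponents of $\lambda_{\tau_v}$ lie in $[-\frac12,\frac12]$, and the $\chi_i$ of Lemma 2 must be unitary. Comparing exponents gives
$$\Pi_v=\bigoplus_i(\chi_i\oplus\chi_i^{-1}),\qquad \Pi'_v=\epsilon_{n,v}$$
for almost all $v$. Strong multiplicity one [JS] concludes. ∎

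For a highest weight $a=(a_1,\dots,a_n)$ of the compact group $G(k_u)$, put $s_i=a_i+n-i+\frac12$. Call $a$ *general* if $a_1>\dots>a_n>0$ and none of the $2n$ numbers $\pm s_i$ is the average of a nonempty set of the others. This excludes only finitely many hyperplanes.

We recall the splitting of [BG, §6.1] in coordinates. The spherical weights of $U(r)\backslash SO(2r)$ are the dominant weights $(b_1,b_1,b_2,b_2,\dots)$, with last entry $0$ if $r$ is odd. If $r$ is even, the sign of the last entry is fixed by an orientation. By the interlacing branching rules, $a$ lies under exactly one $\widehat K$-spherical weight and over exactly one $K$-spherical weight of $H$, namely
$$\hat a=(a_1,a_1,a_3,a_3,\dots),\qquad\bar a=(a_2,a_2,a_4,a_4,\dots).\tag{4}$$
In particular, every $a$ occurs in $L^2(X(k_u))$.

The infinitesimal characters of $\hat a$ and $\bar a$ are $\{\pm s_i\pm\frac12\}$, with $i$ odd and $i$ even respectively. Two zeros are added for whichever group has odd rank, and that group's list does not involve $s_n$. For general $a$ we have $s_i-s_{i+1}\ge2$ and $s_n\ge\frac32$. So neither list contains three consecutive integers.

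Call automorphic representations $\pi,\sigma,\tau$ of $\widehat G,G,H$ *linked* if $\pi$ and $\tau$ are distinguished and both $\operatorname{Hom}_{G(\mathbb A)}(\pi,\sigma)$ and $\operatorname{Hom}_{H(\mathbb A)}(\sigma,\tau)$ are nonzero.

**Proposition 5.** *Suppose that $\pi,\sigma,\tau$ are linked and $\sigma_u$ has general highest weight. Then their parameters are*
$$\Pi_1[2]\boxplus\epsilon_{n+1},\qquad\Pi_1\boxplus\Pi_2,\qquad\Pi_2[2]\boxplus\epsilon_n,$$
*with $\Pi_1$ and $\Pi_2$ regular of degrees $2m'$ and $2m$.*

This agrees with the relevance condition in the non-tempered Gan–Gross–Prasad conjecture [GGP]; see [CCW] for recent progress. We use no case of that conjecture.

*Proof.* Lemma 4 and (4) give $\Pi_1$ and $\Pi_2$, with infinitesimal characters $\{\pm s_i\}_{i\text{ odd}}$ and $\{\pm s_i\}_{i\text{ even}}$ at $u$. No two of the $\pm s_i$ differ by $1$, so the parameter of $\sigma$ is $\Pi_0[1]$ with $\Pi_0$ regular.

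At almost every $v$, the representation $\tau_v$ is the unramified summand of a unitarily induced representation $(\chi_1\circ\det_2)\times\dots\times(\chi_m\circ\det_2)\rtimes1$, where the factors may be taken in any order. The same holds for $\pi_v$. By Lemma 3, every Satake eigenvalue of $\Pi_{1,v}$ or $\Pi_{2,v}$ is one of $\Pi_{0,v}$.

Put $R=r(\Pi_0)$ and $R'=r(\Pi_1)\oplus r(\Pi_2)$. Both have dimension $2n$. Let $\Gamma$ be the Zariski closure of the Galois image in $GL(R)\times GL(R')$. It is reductive, possibly disconnected. Containment of eigenvalue sets is a Zariski closed condition, so Chebotarev's theorem gives:

$(*)$ *For every $g\in\Gamma$, each eigenvalue of $g$ on $R'$ is an eigenvalue of $g$ on $R$.*

The Hodge–Tate grading defines a cocharacter $h$ of $\Gamma$ whose weights on $R'$ are the $2n$ distinct numbers $\pm s_i+\frac12$. Let $T$ be a maximal torus containing the image of $h$. Then $R'$ has $2n$ distinct $T$-weights. By $(*)$ for a generic element of $T$, the representation $R$ has the same weights.

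Let $g$ normalize $T$ and fix a weight $\mu$. Let $c'$ be the scalar by which $g$ acts on the $\mu$-line of $R'$. For $t\in T$, the characteristic polynomial of $tg$ on $R$ is
$$\prod_O\Big(x^{|O|}-c_O\prod_{\mu'\in O}\mu'(t)\Big),$$
where $O$ runs over the orbits of $g$ on the weights and the $c_O$ are nonzero constants. By $(*)$, it vanishes at $x=c'\mu(t)$ for all $t$. Since $T$ is irreducible, one factor vanishes identically. For that factor,
$$|O|\,\mu=\sum_{\mu'\in O}\mu'\qquad\text{and}\qquad c_O=c'^{\,|O|}.$$
Pair the first equation with $h$. Since $a$ is general, $O=\{\mu\}$. So $g$ also acts by $c'$ on the $\mu$-line of $R$.

Only fixed weights contribute to the trace of $g$. Thus $R$ and $R'$ have the same character on the normalizer of $T$. Every semisimple element of $\Gamma$ is conjugate into this normalizer [St, 7.5], so $R\cong R'$. Strong multiplicity one gives $\Pi_0=\Pi_1\boxplus\Pi_2$. ∎

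## 5. Proofs of Theorems B and C

### Globalization

Choose a totally real field with a completion equal to $F$. By weak approximation, choose a CM extension and a totally positive diagonal hermitian form that localize to the given data. The group $G$ is nonsplit at finitely many finite places. Pass to a totally real quadratic extension that is split at our chosen place and nonsplit at those places. It splits their ternary anisotropic kernels. We obtain the situation of §4, together with a place $v_0$ at which the given local data are recovered.

Put $X(k)=K(k)\backslash G(k)$ and $X(\mathbb A)=K(\mathbb A)\backslash G(\mathbb A)$, with base point $o$. Witt's theorem holds over $k$, over each $k_v$, and over almost all $\mathcal O_v$. So these sets are also the corresponding quotients of $\widehat G$.

Fix a general weight $a$ and a finite place $y\ne v_0$. Extend $f_0\in C_c^\infty(X)$ to a function $f=\bigotimes_v f_v$ as follows:

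* $f_{v_0}=f_0$;
* $f_u$ is a fixed nonzero function of $G(k_u)$-type $a$, and $f_v=1$ at the other real places;
* $f_y$ is the indicator function of $oC$, for a compact open subgroup $C\subset G(k_y)$;
* at the remaining places, $f_v$ is the indicator function of $oG(\mathcal O_v)$, for a fixed integral model.

The sum $\Sigma_f(g)=\sum_{x\in X(k)}f(xg)$ is an automorphic form on $\widehat G$, and by restriction on $G$. Write $[G]=G(k)\backslash G(\mathbb A)$.

For fixed $f_0,f_0'$ and all sufficiently small $C$, we claim that
$$\langle\Sigma_f,\Sigma_{f'}\rangle_{[G]}=c(C)\,\langle f_0,f_0'\rangle,\tag{5}$$
where $c(C)>0$ does not depend on $f_0,f_0'$. Indeed, the left side unfolds to
$$\int_{K(\mathbb A)\backslash G(\mathbb A)}\overline{f'(og)}\int_{[K]}\sum_{x\in X(k)}f(xhg)\,dh\,dg.$$
We may take $h$ in a fixed compact subset $D$ of $K(\mathbb A)$. We may take $g$ in a fixed compact set, with $g_y\in C$. Only finitely many $x$ then contribute, uniformly as $C$ shrinks. At $y$ they lie in $oCD_y^{-1}$, and these sets shrink to $\{o\}$. So eventually only $x=o$ contributes, which proves (5).

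The same construction works for $K\backslash H$, with $\bar a$ in place of $a$. We denote its sums by $\Sigma^H$. By unfolding, $\Sigma_f$ and the sums $\Sigma^H$ have components only in distinguished representations of $\widehat G$ and $H$, respectively.

Partial unfolding gives
$$\langle\Sigma_f,\Sigma_{f'}\rangle_{[G]}=\int_{H(\mathbb A)\backslash G(\mathbb A)}\big\langle\Sigma_f(\cdot\,g),\ \Sigma^H_{f'(\cdot\,g)}\big\rangle_{[H]}\,dg.$$
Decompose $\Sigma_f$ into $\widehat G(\mathbb A)$-isotypic parts. Decompose their restrictions to $[G]$ into $G(\mathbb A)$-isotypic parts, and $\Sigma^H$ into $H(\mathbb A)$-isotypic parts. This gives a finite sum
$$\langle\Sigma_f,\Sigma_{f'}\rangle_{[G]}=\sum_{\pi,\sigma,\tau}B_{\pi,\sigma,\tau}(f,f').\tag{6}$$
Every nonzero term belongs to a linked triple in which $\sigma_u$ has weight $a$.

### Proof of Theorem B

A function $f_0$ has only finitely many translates under a compact subset of $G(F)$. By (5), its matrix coefficient agrees on that subset with a positive multiple of the matrix coefficient of $\Sigma_f|_{[G]}$, for $C$ small. Hence the support of $L^2(X)$ lies in the closure of the set of local components $\sigma_{v_0}$ of the representations $\sigma$ that occur in these automorphic forms.

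The squared norm of the $\sigma$-part of $\Sigma_f|_{[G]}$ is $\sum_{\pi,\tau}B_{\pi,\sigma,\tau}(f,f)$. So every such $\sigma$ belongs to a linked triple. Proposition 5, (F3) and (F4) put $\sigma_{v_0}$ in the asserted union, which is closed by Lemma 1.

For $K\backslash H$ the argument is the same, with Lemma 4 in place of Proposition 5. ∎

### Proof of Theorem C

Applying $t_w^{\widehat G}$ or $t^G_w$ to $f_0$ multiplies $B_{\pi,\sigma,\tau}$ by $\operatorname{tr}\lambda_{\pi_{v_0}}(w)$ or $\operatorname{tr}\lambda_{\sigma_{v_0}}(w)$, respectively. Applying the adjoint of $t_w^H$ to $f_0'$ multiplies it by $\operatorname{tr}\lambda_{\tau_{v_0}}(w)$. By Proposition 5 and (F1), each triple that contributes to (6) satisfies
$$\lambda_{\pi_{v_0}}\oplus\lambda_{\tau_{v_0}}=\lambda_{\sigma_{v_0}}\otimes(\nu^{1/2}\oplus\nu^{-1/2})\oplus1\oplus\eta.$$
Choose $C$ so that (5) holds for the four pairs of functions involved. Then the difference $\Delta$ of the two sides of the theorem satisfies $\langle\Delta f_0,f_0'\rangle=0$. Since $f_0$ and $f_0'$ are arbitrary, $\Delta=0$. ∎

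### The joint spectrum

By Theorem B and (F1), the space $L^2(X)$ carries three projection-valued measures:

* $\mathsf P_0$ on $\Phi_n$, from the action of $G$;
* $\mathsf P_1$ on $\Phi_{m'}$, from the action of $\widehat G$;
* $\mathsf P_2$ on $\Phi_m$, from $L^2(X)=\operatorname{Ind}_H^GL^2(K\backslash H)$.

**Corollary 6.** *These measures commute. Their joint measure is carried by the triples $(\phi_1\oplus\phi_2,\phi_1,\phi_2)$.*

*Proof.* Both $\mathsf P_1$ and $\mathsf P_2$ commute with $G$, hence with $\mathsf P_0$. The operators $T_i(w)=\int\operatorname{tr}\lambda_\phi(w)\,d\mathsf P_i(\phi)$ are bounded and normal. Theorem C says that
$$T_0(w)=T_1(w)+T_2(w).$$
So $T_2(w)$ commutes with $\mathsf P_1$. As $w$ runs over a countable dense subset of $W_F$, the functions $\operatorname{tr}\lambda_\phi(w)$ separate tempered parameters, and therefore generate the Borel structure. Both assertions follow. ∎

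This gives Theorem A(2) with some measure on $\Phi_{m'}\times\Phi_m$. It remains to control that measure.

## 6. The representations in the even case

From now on $E=F\times F$. Write $W=L\oplus L^*$ and $K=GL(L)$. Choose a hyperbolic basis $v_1,\dots,v_n,v_1^*,\dots,v_n^*$ contained in $L\cup L^*$, with $v_i\in L$ for odd $i$ and $v_i\in L^*$ for even $i$. Let $P_j$ be the stabilizer of $\langle v_1,\dots,v_j\rangle$. Let $z_j(t)$ multiply these $j$ vectors by $t$, multiply their duals by $t^{-1}$, and fix the other basis vectors.

**Proposition 7.** *Let $\tau$ be an irreducible $K$-distinguished representation in the support of $L^2(X_{2n})$, and let $\phi\in\Phi_m$ be its parameter from Theorem B.*

(a) *The Jacquet module of $\tau$ along $P_n$ has a nonzero Whittaker functional for $GL_n$.*

(b) *If $n$ is even, then $\tau\cong J(\phi)$ and $\dim\operatorname{Hom}_K(\tau,\mathbb C)=1$.*

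*Proof. Step 1: a bound on exponents.* By (1), the restriction of $\tau$ to $SO_{2n-1}$ is weakly contained in $L^2(X_{2n-1})$. It is therefore tempered, by Theorem B (or, for $n=2$, because $GL_1$ is amenable). By [CHH], its smooth matrix coefficients are bounded by multiples of Harish-Chandra's function $\Xi$ for $SO_{2n-1}$.

For $j\le n-1$, the cocharacter $z_j$ is conjugate into $SO_{2n-1}$. By Casselman's asymptotic formula, for $|t|<1$ every eigenvalue of $z_j(t)$ on the unnormalized Jacquet module along $P_j$ has absolute value at most
$$|t|^{b_j},\qquad b_j=\sum_{i=1}^j\big(n-i-\tfrac12\big).\tag{7}$$

*Step 2: unfolding.* We adapt the mirabolic argument used for linear periods, as in [Ma]. Put
$$V_j=\langle v_i,v_i^*:i>j\rangle,\qquad U_j=\exp(v_j\wedge V_j),\qquad K_j=K\cap SO(V_j).$$
Let $A_j$ be whichever of $V_j\cap L$ and $V_j\cap L^*$ contains $v_{j+1}$, and put $A_n=0$. Then $K_j=GL(A_j)$ and $K\cap U_j=\exp(v_j\wedge A_j)$.

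The characters of $U_j$ trivial on $K\cap U_j$ are
$$\exp(v_j\wedge x)\mapsto\theta((x,v)),\qquad v\in A_j.$$
Let $\theta_j$ be the one with $v=v_{j+1}$. Put $\tau_1=\tau$ and $\tau_{j+1}=(\tau_j)_{U_j,\theta_j}$. Then $\tau_n$ is the space of Whittaker coinvariants of the Jacquet module along $P_n$.

Set $e_j=0$ for odd $j$ and $e_j=1$ for even $j$, and
$$c_j=\sum_{i=2}^j(n-i)+\Big\lfloor\frac{j-1}2\Big\rfloor.$$
Let $\mathcal L_j$ be the space of $(K\cap U_j)$-invariant functionals on $\tau_j$ that transform under $z_j(t)g$, for $g\in K_j$, by $|t|^{c_j}|\det_{A_j}g|^{e_j}$. Thus $\operatorname{Hom}_K(\tau,\mathbb C)\subset\mathcal L_1$.

Let $j\le n-1$. The group $M_j=z_j(F^\times)\times K_j$ is transitive on the nontrivial characters above. The stabilizer of $\theta_j$ is $S=M_{j+1}\ltimes(K\cap U_{j+1})$. Hence there is an exact sequence
$$0\to\operatorname{ind}_S^{M_j}\tau_{j+1}\to(\tau_j)_{K\cap U_j}\to(\tau_j)_{U_j}\to0.$$
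At $z_{j+1}(t)g$, with $g\in K_{j+1}$, the modulus $\delta_S$ equals $|t|^{n-j-1}|\det_{A_{j+1}}g|$. The determinant of the same element on $A_j$ is $t\,(\det_{A_{j+1}}g)^{-1}$. Since
$$c_{j+1}=c_j+e_j+n-j-1,\qquad e_{j+1}=1-e_j,$$
restriction and (3) give a map $\mathcal L_j\to\mathcal L_{j+1}$.

An element of its kernel factors through $(\tau_j)_{U_j}$, which is a quotient of the Jacquet module along $P_j$. But
$$c_j-b_j=-(n-1)+\Big\lfloor\frac{j-1}2\Big\rfloor+\frac j2\le j-(n-1)-\frac12<0.$$
By (7) the kernel is zero. So $\operatorname{Hom}_K(\tau,\mathbb C)$ injects into $\mathcal L_n$, which proves (a).

*Step 3: the case $n=2m$.* We have $c_n-\sum_{i=1}^n(n-i)=-m$. Hence the normalized Jacquet module along $P_n$ has an irreducible quotient $\rho\nu^{-1/2}$, where $\rho$ has trivial central character.

By (7), the normalized exponents of $\rho\nu^{-1/2}$ along $z_j$ have real part at least $-j/2$. Those of $\rho$ are therefore nonnegative, and $\rho$ is tempered by Casselman's criterion. Thus $\tau$ is the unique irreducible subrepresentation of $\operatorname{Ind}_{P_n}(\rho\nu^{-1/2})$.

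In the Jacquet module of this induced representation, $\rho\nu^{-1/2}$ is the only constituent with its central character, and it occurs once [BJ]. Uniqueness of Whittaker functionals gives $\dim\mathcal L_n\le1$.

Finally, consider the virtual representation $D=\lambda_\rho-\lambda_\phi$. Computing $\lambda_\tau$ in two ways gives $D=-\nu D^\vee$. Since $\rho$ and $\phi$ are tempered, $D^\vee$ is the complex conjugate $\overline D$. Conjugating the equation gives $\overline D=-\nu D$. So $D=\nu^2D$, and hence $D=0$. Thus $\rho=\rho_\phi$. ∎

The next lemma is a nonvanishing statement for local descent.

**Lemma 8.** *Let $n=2m$, and let $\pi$ be an irreducible $\widehat K$-distinguished representation in the support of $L^2(\widehat K\backslash\widehat G)$. Let $\kappa$ be any irreducible supercuspidal representation of $GL_m$. Then $\pi|_G$ has an irreducible subquotient $\sigma$ such that $\lambda_\sigma$ contains an unramified twist of $\lambda_\kappa$.*

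*Proof.* We use [GGS, Theorem A]. It says the following. Let $(s,\tilde\varphi)$ be a Whittaker pair, and let $\varphi$ lie in the closure of the orbit of $\tilde\varphi$ under the centralizer of $s$. If a representation has a degenerate Whittaker model for $(s,\tilde\varphi)$, then it has a generalized Whittaker model for $\varphi$.

Apply Proposition 7(a) to $\widehat G=SO_{4m+2}$, and then this theorem with $\varphi=\tilde\varphi$. We find that $\pi$ has a generalized Whittaker model for a regular nilpotent element $\tilde\varphi$ of a Siegel Levi subalgebra $\mathfrak{gl}_{2m+1}$.

Under the associated $\mathfrak{sl}_2$, the space $\widehat W$ is the tensor product of the $(2m+1)$-dimensional irreducible module with a hyperbolic plane. Split that plane into two orthogonal lines, and write $\tilde\varphi=\varphi_1+\varphi_2$ accordingly. A hyperbolic plane represents every nonzero scalar. So after choosing the splitting suitably and conjugating, we may assume that the zero weight line of the first summand is $Fe$.

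The torus of the second $\mathfrak{sl}_2$ commutes with the neutral element of $\tilde\varphi$, fixes $\varphi_1$, and contracts $\varphi_2$ to zero. A second application of the theorem gives a generalized Whittaker model for $\varphi_1$.

Let $Y\subset e^\perp$ be the $m$-dimensional span of the positive weight vectors in the first summand. Let $U$ and $\widehat U$ be the unipotent radicals of the stabilizers of $Y$ in $G$ and $\widehat G$. Then $\widehat U/U=Y\wedge e$. The model for $\varphi_1$ is precisely a Whittaker functional on $\pi_U$, viewed as a representation of the mirabolic group $GL(Y)\ltimes Y$.

By [BZ, §3], $\pi_U$ contains the compactly induced Gelfand–Graev representation of that group. Its restriction to $GL(Y)$ is the Gelfand–Graev representation of $GL_m$, which has $\kappa$ as a quotient. Jacquet functors respect the Bernstein decomposition, so the lemma follows from (F1). ∎

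## 7. The measure

In this section induction is unitary. We use the Whittaker–Plancherel theorem ([De], [SV, §6.3]) together with the existence of a generic member in each tempered packet [Ar, Proposition 8.3.2]. They show that the unitary Gelfand–Graev representation $\mathcal W_m$ of $SO_{2m+1}$ is tempered, and that its spectral measure class on $\Phi_m$ is $d\phi$.

**Lemma 9.** *Fix a parabolic subgroup of $H$ with Levi factor $GL_{2d}\times H_0$, and a unitary representation $\tau_0$ of $H_0$. There is a unitary representation $\mathcal B$ of $SO_{2(n-d)+1}$ such that, for every irreducible tempered representation $\rho$ of $GL_d$,*
$$\operatorname{Ind}_H^G\big(S(\rho)\rtimes\tau_0\big)\cong\rho\rtimes\mathcal B.$$
*If $2d=n$ and $\tau_0=1$, then $\mathcal B=\mathcal W_d$.*

*Proof.* The case $d=0$ is trivial. Otherwise let $Y$ be the isotropic subspace of dimension $2d$. Let $U\subset U^+$ be the unipotent radicals of its stabilizers in $H$ and $G$.

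First induce from $(GL(Y)\times H_0)U$ to $(GL(Y)\times H_0)U^+$. Modulo $U$, this induces $S(\rho)$ from $GL(Y)$ to $GL(Y)\ltimes Y$. By Fourier transform on $Y$, the result is induced from the representation $S(\rho)|_{\mathrm{Mir}}\otimes\theta$ of $\mathrm{Mir}\ltimes Y$. Here $\mathrm{Mir}\subset GL(Y)$ is the mirabolic subgroup.

The highest shifted derivative of $S(\rho)$ is $\rho$ [LM]. By Bernstein's theorem [Be1], $S(\rho)|_{\mathrm{Mir}}$ is therefore induced from
$$\begin{pmatrix}g&*\\0&x\end{pmatrix}\mapsto\rho(g)\,\theta\Big(\sum_i x_{i,i+1}\Big),$$
with $g\in GL_d$ and $x$ upper unitriangular of size $d$. So our representation of $GL(Y)\ltimes Y$ is induced from the same formula, with $x$ of size $d+1$.

The full inducing subgroup in $G$ is $(GL_d\times R)\ltimes U_d^G$. Here $U_d^G$ is the unipotent radical of a parabolic with Levi factor $GL_d\times SO_{2(n-d)+1}$, and it acts trivially. The group $R$ is a Bessel subgroup of the second factor, and it acts by $\tau_0\otimes\theta$. By induction in stages, we may take $\mathcal B=\operatorname{Ind}_R(\tau_0\otimes\theta)$. If $2d=n$, then $R$ is a maximal unipotent subgroup and its character is generic. ∎

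**Lemma 10.** $L^2(X_{4m+2})\cong1\rtimes L^2(X_{4m})$.

*Proof.* Induce first from $GL(L)$ to $GL(L)\ltimes\bigwedge^2L$, and take the Fourier transform. Alternating forms $\omega$ of maximal rank on $L$ form one orbit of full measure. So $L^2(X_{2n})$ is induced from the character $\theta\circ\omega$ of $GL(L)_\omega\ltimes\bigwedge^2L$.

For odd $n$, let $l$ be the radical of $\omega$. The inducing group contains $GL(l)$ and the unipotent radical of the stabilizer of $l$, and the character is trivial on both. The quotient by these subgroups is the inducing datum for $L/l$. Induction in stages concludes. ∎

### Proof of Theorem A(1)

Take $n=2m$ in (1), so that $X=X_{4m+1}=X_{4m+2}$. We show that $\mathsf P_1$ has measure class $d\phi$.

Let $\kappa$ be a unitary supercuspidal representation of $GL_m$ that is not an unramified twist of $\kappa^\vee$. Let $\Omega_\kappa\subset\Phi_m$ be the component $\{\phi_{\kappa\chi}\oplus\phi_{\kappa\chi}^\vee\}$. By (F2), the corresponding packets of $H$ consist of the constituents of $S(\kappa\chi)\rtimes1$, for the two classes of Siegel parabolics. These unitary representations are irreducible, because the geometric lemma shows that $S(\kappa\chi)$ occurs only once in their Jacquet module.

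By Lemma 9, they induce to the representations $\kappa\chi\rtimes\mathcal W_m$ of $G$. By Corollary 6, on the range of $\mathsf P_2(\Omega_\kappa)$ the variable $\phi_1$ is the spectral parameter of $\mathcal W_m$. So for every Borel set $Z\subset\Phi_m$,
$$\mathsf P_1(Z)\,\mathsf P_2(\Omega_\kappa)\ne0\iff Z\text{ is not }d\phi\text{-null and }\mathsf P_2(\Omega_\kappa)\ne0.\tag{8}$$

Now let $Z$ be a Borel subset of a component $\Omega$, with $\mathsf P_1(Z)\ne0$. Choose $\kappa$ as above so that no unramified twist of $\lambda_\kappa$ occurs in $\lambda_\phi$ for $\phi\in\Omega$. This is achieved by twisting any supercuspidal by a character of sufficiently large order on $\mathcal O_F^\times$. Let $\mathcal D\subset\Phi_n$ be the set of $\phi$ such that $\lambda_\phi$ contains an unramified twist of $\lambda_\kappa$.

The range of $\mathsf P_1(Z)$ is a nonzero $\widehat G$-subrepresentation of $L^2(X)$. Almost every representation in its spectrum is $\widehat K$-distinguished [Be2], so it weakly contains a distinguished irreducible $\pi$. If $\mathsf P_0(\mathcal D)$ vanished on this range, the corresponding Bernstein projectors of $G$ would vanish on $\pi$. This contradicts Lemma 8. Hence $\mathsf P_1(Z)\mathsf P_0(\mathcal D)\neq0$.

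Suppose that $\phi_1\in\Omega$ and $\phi_1\oplus\phi_2\in\mathcal D$. Then $\lambda_{\phi_2}$ contains a twist of $\lambda_\kappa$ and its dual. These are distinct and have total dimension $2m$, so $\phi_2\in\Omega_\kappa$. Corollary 6 now gives $\mathsf P_1(Z)\mathsf P_2(\Omega_\kappa)\ne0$. By (8), $Z$ is not null.

Since some such $Z$ exists, this argument also produces a $\kappa$ with $\mathsf P_2(\Omega_\kappa)\ne0$. For that $\kappa$, (8) shows that $\mathsf P_1$ is nonzero on every non-null set. So $\mathsf P_1$ has class $d\phi$.

By Lemma 10 and (F1), the spectral measure of $L^2(X_{4m})$ on $\Phi_m$ also has class $d\phi$. Almost everywhere, the Plancherel multiplicity of $\tau$ is at most $\dim\operatorname{Hom}_K(\tau,\mathbb C)$ [Be2]. Proposition 7(b) gives the first formula, and Lemma 10 gives the second. By Theorem B, the fibres lie almost everywhere in the required packets. ∎

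### Proof of Theorem A(2)

Let $n\geq2$ be arbitrary. By Corollary 6, it suffices to show that the joint spectral measure of $(\phi_1,\phi_2)$ is absolutely continuous with respect to $d\phi_1\,d\phi_2$. By part (1), both of its marginals are absolutely continuous.

Restrict $\phi_2$ to a component, parametrized as in (2). By (F2) and generic irreducibility of parabolic induction [Re, VI.8], for almost every $\chi$ we have $J(\phi_2)\cong S(\rho_\chi)\rtimes\tau_0$. Here the parabolic and $\tau_0$ range over a finite set. For odd $n$, we also use
$$1\rtimes\big(S(\rho_\chi)\rtimes\tau_0\big)\cong S(\rho_\chi)\rtimes(1\rtimes\tau_0).$$
So for either parity, the corresponding part of $L^2(X_{2n})$ is, up to multiplicities, a finite sum of integrals
$$\int_A^\oplus S(\rho_\chi)\rtimes\tau_0'\,d\chi,$$
with $A$ a Borel set and $\tau_0'$ a fixed unitary representation.

By Lemma 9, such an integral induces to $\int_A^\oplus\rho_\chi\rtimes\mathcal B\,d\chi$, with $\mathcal B$ independent of $\chi$. Decompose $\mathcal B=\int^\oplus\sigma'\,d\beta(\sigma')$ into irreducibles. For almost every $(\sigma',\chi)$, Corollary 6 and (F1) give
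$$\lambda_{\phi_1}+\lambda_{\phi_2}=\lambda_{\rho_\chi}+\lambda_{\sigma'}+\lambda_{\rho_\chi}^\vee,\qquad\text{that is,}\qquad\lambda_{\phi_1}=\lambda_{\sigma'}-\lambda_{\phi_0}.$$
Thus $\phi_1$ depends only on $\sigma'$, and $\phi_2$ only on $\chi$. On this piece the joint measure class is therefore the product of its two marginals. Each is dominated by a marginal of the full measure, so the product is absolutely continuous. There are countably many pieces, and the theorem follows. ∎
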